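\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lp}{\lessapprox}
\newcommand{\bs}{\bar\sigma}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{\scshape Computationally Optimal Estimation in Misspecified Permuted Monotone Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In metagenomics, crowdsourcing and tournaments, the mean of a data matrix is close to monotone after reordering, but seldom exactly so. We study the estimation, at noise level $\sigma$, of an arbitrary bounded $n\times p$ matrix lying within Frobenius distance $\Delta$ of a class of permuted monotone matrices. With one unknown permutation, we show that misspecification has no computational cost. With two unknown permutations, a setting that contains strong stochastic transitivity, we determine the cost for every $\Delta^2\ge\sigma^2(n\vee p)$. Up to logarithmic factors, the minimax risk is $\Delta^2$, a polynomial-time estimator that does not know $\Delta$ attains
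\[
\Delta^2+\sigma(np)^{3/8}\Delta^{3/4},
\]
and no polynomial of polylogarithmic degree does better. For tournaments with $n$ players and $\sigma=1$, this gives an efficient oracle inequality with remainder $n^{6/5}$, in place of the $n^{3/2}$ of singular value thresholding. The exponent $6/5$ is optimal in the low-degree framework, although the statistically optimal remainder is $n$.

\bigskip
\noindent\emph{KEY WORDS}: Low-degree lower bound; Oracle inequality; Sorting; Statistical-computational gap; Strong stochastic transitivity.
\end{abstract}

\section{INTRODUCTION}

\subsection{Motivating Examples from Microbiome Studies and Ranking}

Bacterial growth rates can be read from metagenomic data once the contigs of an assembly are ordered by their distance from the replication origin. Ma, Cai and Li (2021) modeled the log-coverages by a matrix whose rows become nondecreasing after an unknown permutation of the columns. They analyzed a projection estimator of this permutation under separation and eigengap conditions. Since assemblies contain repeats and contaminants, the monotonicity is only approximate.

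Ranking problems have the same structure with two permutations. In crowdsourcing, the probability of a correct answer increases with the ability of the worker and with the ease of the question. In a tournament with strong stochastic transitivity (SST), a better player has a better chance against every opponent. These models are also approximations, because workers have specialties and some triples of players are intransitive. Least squares tolerates such departures, but it searches over all permutations. This paper asks how much of that tolerance can be had in polynomial time.

\subsection{A Misspecified Permuted Monotone Matrix Model}

Let $\Theta\in[0,1]^{n\times p}$ be arbitrary, with $n,p\ge2$, and let $1\le\sigma^2\le n\wedge p$ be known. All results hold under either of two sampling schemes.
\begin{itemize}
\item[(A1)] We observe $\Theta+Z$, where $Z$ has i.i.d.\ $N(0,\sigma^2)$ entries.
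\item[(A2)] Independently for each position $(r,c)$, we observe a Poisson$(\sigma^{-2})$ number of independent Bernoulli$(\Theta_{rc})$ variables.
\end{itemize}
Scheme (A2) is the usual model of partially observed comparisons (Mao, Pananjady and Wainwright, 2020).

Let $\cM_1$ be the set of matrices in $[0,1]^{n\times p}$ whose rows are nondecreasing after a permutation of the columns. A matrix is \emph{bi-isotonic} if all its rows and columns are nondecreasing. Let $\cM_2\subset\cM_1$ consist of the matrices that are bi-isotonic after a permutation of the rows and a permutation of the columns. A \emph{tournament matrix} is a square matrix with $\Theta_{rc}+\Theta_{cr}=1$. It is SST if its rows are totally ordered entrywise, and it then belongs to $\cM_2$. Our main parameter space is
\[
\cM_2(\Delta)=\big\{\Theta\in[0,1]^{n\times p}:\ \operatorname{dist}(\Theta,\cM_2)\le\Delta\big\},
\]
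where the distance is in Frobenius norm. Throughout, we write
\begin{equation}\label{rates}
\omega=\sigma^2(n\vee p),\qquad r_*=\sigma^{8/5}(np)^{3/5},\qquad
\psi(\Delta)=\Delta^2+\sigma(np)^{3/8}\Delta^{3/4}=\Delta^2+r_*^{5/8}(\Delta^2)^{3/8}.
\end{equation}
Up to logarithms, $\omega$ is the minimax squared Frobenius risk over $\cM_2$ (Mao et al., 2020).

\subsection{Related Problems and Earlier Results}

For one permutation, Flammarion, Mao and Rigollet (2019) obtained the minimax rate and an oracle inequality for least squares. Pilliat, Carpentier and Verzelen (2024) attained that rate in polynomial time when the model holds exactly.

For two permutations, take $n=p$ and $\sigma=1$. The minimax rate is $n$, while singular value thresholding gives $n^{3/2}$ (Chatterjee, 2015; Shah, Balakrishnan, Guntuboyina and Wainwright, 2017). The efficient rate was lowered to $n^{5/4}$ by Mao et al.\ (2020), and to $n^{7/6}$ by Liu and Moitra (2020) and Pilliat et al.\ (2024). Single level sets can be estimated optimally (Graf, Carpentier and Verzelen, 2024). A statistical-computational gap has long been conjectured for the whole matrix; see the survey of Carpentier and Verzelen (2025). Shah, Balakrishnan and Wainwright (2019) proved a planted clique barrier for the different task of adapting to block structure.

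The guarantees below $n^{3/2}$ all assume the exact model. The best efficient oracle inequality we know of is that of singular value thresholding (Koltchinskii, Lounici and Tsybakov, 2011), whose remainder here is $n^{3/2}$.

\subsection{Main Contributions and Organization}

We obtain matching algorithmic and computational lower bounds over $\cM_2(\Delta)$, for all $n,p,\sigma$ as above and all $\omega\le\Delta^2\le np$. The common rate is $\psi(\Delta)$; Table \ref{tab} gives the square case. The range starts at departures so small that they leave the minimax rate unchanged. The lower bound is unconditional for low-degree polynomial estimators, a standard proxy for efficient computation (Schramm and Wein, 2022; Luo and Gao, 2024). Its extension to all polynomial-time algorithms is, as usual, a conjecture.

\begin{table}[h]
\centering
\caption{Squared Frobenius risk over $\cM_2(\Delta)$ for $n=p$ and $\sigma=1$, up to logarithms.}\label{tab}
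\medskip
\begin{tabular}{lccc}
\hline
 & $\Delta^2=n$ & $n\le\Delta^2\le n^{6/5}$ & $n^{6/5}\le\Delta^2\le n^2$\\
\hline
Minimax risk (Proposition \ref{p.minimax}) & $n$ & $\Delta^2$ & $\Delta^2$\\
Polynomial-time upper bound (Theorem \ref{t.two}) & $n^{9/8}$ & $(n\Delta)^{3/4}$ & $\Delta^2$\\
Low-degree lower bound (Theorem \ref{t.low}) & $n^{9/8}$ & $(n\Delta)^{3/4}$ & $\Delta^2$\\
\hline
\end{tabular}
\end{table}

Several ideas come from earlier work. Sorting followed by isotonic projection appears in Chatterjee and Mukherjee (2019) and Mao et al.\ (2020), and the latter also average over blocks of columns. Spectral methods on the informative columns of a group of rows are due to Liu and Moitra (2020) and Pilliat et al.\ (2024). Level sets are central in Graf et al.\ (2024). The fastest of these procedures accumulate comparisons that are certified to be correct, and misspecification invalidates such certificates. We use a contraction argument instead. Its main step splits every level set of the current residual into long rows, long columns and a corner, and resolves each part by a different clustering.

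Section 2 describes the estimator. Sections 3 and 4 treat one and two permutations. Section 5 gives the lower bounds, and Section 6 discusses what remains open. The theorems are proved in Section 7, and the auxiliary results in the Supplement.

\subsection{Notation and Definitions}

We write $\|\cdot\|$ for the Euclidean or Frobenius norm, $\|\cdot\|_\op$ for the operator norm and $\|\cdot\|_*$ for the nuclear norm. Row $r$ of $A$ is $A_r$. Put $\ell=\log_2(2np)$. The letters $c,C$ denote positive absolute constants, except that $c$ also indexes columns. We write $x\lesssim y$ if $x\le Cy$, and $x\lp y$ if $x\le C\ell^Cy$.

A family of vectors is a \emph{chain} if it is totally ordered entrywise. A partition of the rows into \emph{cells} is identified with the orthogonal projection $P$ that averages within cells. Running times are expected numbers of arithmetic operations. Convex programs need only be solved to additive accuracy one.

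\section{ESTIMATION VIA SORTING AND LOCAL REFINEMENT}

The estimator alternates between reducing the error and restoring monotonicity.

\subsection{Sorting}

\begin{definition}[Sorting Operator]
Given a matrix $A$, say that row $r$ \emph{beats} row $r'$ if $\|(A_r-A_{r'})_+\|>\|(A_{r'}-A_r)_+\|$. Let $\hat\pi(r)$ be the position of $r$ when the rows are sorted by increasing number of wins. All ties are broken arbitrarily. Define $\hat\eta$ likewise for the columns. Then $\mathfrak s(A)$ is the projection of $A$ onto the matrices in $[0,1]^{n\times p}$ that are bi-isotonic in the orders $\hat\pi,\hat\eta$. For $\cM_1$, only the columns are sorted and only the rows are required to be monotone.
\end{definition}

Counting wins is a classical ranking rule; see Coppersmith, Fleischer and Rudra (2010) and Flammarion et al.\ (2019). For $\Theta^*\in\cM_2$ with sorted version $\Theta^\uparrow$, the \emph{permutation loss} is
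\[
L(\Theta^*)=\sum_{r,c}\big(\Theta^\uparrow_{\hat\pi(r),\hat\eta(c)}-\Theta^*_{rc}\big)^2 .
\]
For $\cM_1$ the rows are left in place.

\begin{proposition}\label{p.sort}
For every matrix $A$ and every $\Theta^*$ in the class,
$\|\mathfrak s(A)-\Theta^*\|^2+L(\Theta^*)\lesssim\ell\|A-\Theta^*\|^2+1$.
\end{proposition}

\subsection{Clustering in Operator Norm}

Chains are well approximated by averages over a few cells.

\begin{proposition}\label{p.chain}
Let $\Psi$ have at most $n\vee p$ rows, which form a chain. For every integer $m\ge1$, some partition into at most $m$ cells satisfies $\|(I-P)\Psi\|^2\lesssim\ell\|\Psi\|^2/m$. Moreover, $\|\Psi\|_*\lesssim\ell^{3/2}\|\Psi\|$.
\end{proposition}

The Frobenius norm of the noise is too large for $k$-means to find such cells. The next result uses only the operator norm. It returns a random partition that is good along any fixed direction, without being told the direction.

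\begin{proposition}\label{p.cluster}
Let the rows of $A$ be divided into groups, and let $\mathcal P$ be the set of partitions that split each group into at most $m$ cells. In time polynomial in the dimensions and in $\|A\|_\op$, one can sample $P\in\mathcal P$ such that, for every fixed vector $w$,
\[
\E\|(I-P)Aw\|^2\lesssim\Big(1+\min_{P_0\in\mathcal P}\|(I-P_0)A\|_\op^2\Big)\|w\|^2 .
\]
\end{proposition}

The proof combines $k$-means with matrix multiplicative weights (Arora and Kale, 2016). Measuring a clustering by the operator norm goes back to Kumar and Kannan (2010).

\subsection{Penalized Refinement}

Assume first that $n$ and $p$ are powers of two. We turn the data into $J=3\ell$ independent \emph{copies}, each of the form $Y=\Theta+Z$ with independent centered noise entries. Under (A1), add $\sqrt J\sigma(G_j-\bar G)$ to the data, where $G_1,\dots,G_J$ are independent standard Gaussian matrices with average $\bar G$. Under (A2), assign each observation to a uniformly random copy and multiply the number of successes by $J\sigma^2$. Let $\bs=C\ell^2\sigma$, with $C$ large enough for Lemma \ref{l.noise} below.

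A \emph{piece} $\cV$ is the linear space of matrices that are supported on a given rectangle and constant on products of given row cells and column cells. If there are $n_1$ row cells and $n_2$ column cells, its weight is $\lambda_\cV=\bs\sqrt{n_1+n_2+\sigma^2}$.

A \emph{round} starts from the current estimate $M$ and uses three fresh copies. From $M$ and the first two copies it builds a family of pieces, specified in Sections 3 and 4. With the third copy $Y$ it computes
\begin{equation}\label{fit}
(\hat G_\cV)\in\mathop{\rm arg\,min}_{G_\cV\in\cV}\ \Big\|Y-M-\sum_\cV G_\cV\Big\|^2+2\sum_\cV\lambda_\cV\|G_\cV\|_*,
\qquad M'=\mathfrak s\Big(M+\sum_\cV\hat G_\cV\Big).
\end{equation}
We start from $M=0$ and run $\ell$ rounds.

For general $n,p$, cover the matrix by four submatrices whose dimensions are the largest powers of two not exceeding $n$ and $p$. Estimate each, and assemble the results. In all cases, a last application of $\mathfrak s$ gives the estimator $\hat\Theta$ and the estimated orders.

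\subsection{Evaluation Criteria}

We bound the risk $\E\|\hat\Theta-\Theta\|^2$ and the permutation loss relative to any monotone approximation $\Theta^*$ of $\Theta$. An estimator has \emph{degree at most $D$} if each of its entries is a polynomial of degree at most $D$ in the observations. Under (A2), its coefficients may depend arbitrarily on the numbers of observations at all positions.

\section{A MODEL WITH ONE PERMUTATION}

We begin with $\cM_1$, where no clustering is needed. Label the columns so that the rows of $M$ are nondecreasing, and put $h=(\sigma^2/p)^{1/3}$. Consider the dyadic intervals of columns of length at least $\sigma^2$. Such an interval is a \emph{leaf} of row $r$ if it is maximal among those on which $M_r$ oscillates by at most $h$. For each interval $Q$, let $I_Q$ be the set of rows having $Q$ as a leaf. The piece $\cV_Q$ consists of all matrices supported on $I_Q\times Q$.

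\begin{theorem}[Oracle Inequality, One Permutation]\label{t.one}
For all $\Theta\in[0,1]^{n\times p}$ and $\Theta^*\in\cM_1$, the polynomial-time estimator $\hat\Theta\in\cM_1$ satisfies
\[
\E\|\hat\Theta-\Theta\|^2+\E L(\Theta^*)\lp\|\Theta-\Theta^*\|^2+\sigma^2p+\sigma^{4/3}np^{1/3}.
\]
\end{theorem}

\begin{remark}
The remainder is the minimax rate for estimating a matrix in $\cM_1$ (Flammarion et al., 2019; Pilliat et al., 2024). No separation or eigengap is assumed.
\end{remark}

\section{A MODEL WITH TWO PERMUTATIONS}

Label the rows and columns so that $M$ is bi-isotonic. For a large absolute constant $C_0$, set
\[
\epsilon=\ell^{-C_0},\qquad \Lambda=\epsilon^{-4}\psi(\sqrt\omega)/\omega .
\]
Let $h$ range over $2^{-1},\dots,2^{-\ell}$. The \emph{levels} of $h$ are the numbers $K=1,2,4,\dots$ with $K\le nph/\omega$. At level $K$, the rows are cut into $K$ consecutive \emph{strips} $R$ of size $a=n/K$, and the columns into $K$ strips $Q$ of size $b=p/K$. Note that $a,b\ge\sigma^2$. The products $R\times Q$ are the \emph{blocks}.

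\begin{definition}
For given $h$, a \emph{leaf} is a block that is maximal among those on which $M$ oscillates by at most $\epsilon h$. For given $(h,K)$, let $d_R$ and $d_Q$ be the numbers of level-$K$ leaves in the strips $R$ and $Q$. The leaves in $R$ form a rectangle $R\times W_R$. The restriction of a matrix $A$ to this rectangle is denoted by $A_{[R]}$.
\end{definition}

For each $(h,K)$, put $m=\lceil\Lambda nph/(K\omega)\rceil$, and let $Y',Y''$ be the first two copies of the round. Proposition \ref{p.cluster} is used to sample four partitions, each with at most $m$ cells per strip.
\begin{itemize}
\item[$P_1$:] In each row strip $R$ separately, cluster the positive semidefinite square root of the positive spectral part of
\[
\tfrac12\big(Y'_{[R]}Y''^\top_{[R]}+Y''_{[R]}Y'^\top_{[R]}\big)+\gamma_RI,\qquad \gamma_R=\bs^2\big(4a+\sqrt{ab\,d_R}\big).
\]
\item[$P_2$:] In each row strip $R$ separately, cluster the $a\times d_R$ matrix of row sums of $Y'$ over the leaves, divided by $\sqrt b$.
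\item[$P_3$:] Cluster the whole matrix $Y'$, set to zero outside the level-$K$ leaves, with the row strips as groups.
\item[$P_4$:] Partition the columns as in $P_2$, after transposition.
\end{itemize}
Each of $P_1,P_2,P_3$ and each column strip $Q$ define a piece: the matrices supported on the level-$K$ leaves in $Q$ whose rows agree within cells. Symmetrically, $P_4$ and each row strip define a piece. The construction does not involve $\Delta$.

\begin{theorem}[Upper Bound, Two Permutations]\label{t.two}
Let $\Theta\in[0,1]^{n\times p}$, $\Theta^*\in\cM_2$ and $\Delta^2=\|\Theta-\Theta^*\|^2\vee\omega$. The polynomial-time estimator $\hat\Theta\in\cM_2$ satisfies
\[
\E\|\hat\Theta-\Theta\|^2+\E L(\Theta^*)\lp\Delta^2+\sigma(np)^{3/8}\Delta^{3/4}.
\]
\end{theorem}

By \eqref{rates}, $\psi(\Delta)\le2\Delta^2+r_*$. This gives the following.

\begin{corollary}[Oracle Inequality]\label{c.oracle}
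For every $\Theta\in[0,1]^{n\times p}$,
\[
\E\|\hat\Theta-\Theta\|^2\lp\operatorname{dist}^2(\Theta,\cM_2)+\sigma^2(n\vee p)+\sigma^{8/5}(np)^{3/5}.
\]
\end{corollary}

\begin{remark}
The following heuristic explains the rate. Take a $K\times K$ staircase of blocks with steps $1/K$. In a fraction $\tau$ of the blocks, raise by $1/K$ a hidden corner made of a fraction $\tau$ of the rows and of the columns. The hidden part has squared norm $H=\tau^3np/K^2$. Its row averages, column averages and average across blocks are what $P_2$, $P_4$ and $P_3$ detect. Each has squared norm about $\tau H$, so misspecification can erase them when $\tau H\le\Delta^2$. What is left is detected by $P_1$ only when $H\ge\sigma^2\sqrt{npK}$. Equality in both conditions gives $H=\sigma(np)^{3/8}\Delta^{3/4}$.
\end{remark}

\section{LOWER BOUNDS AND OPTIMALITY}

Without computational constraints, the risk is that of the approximation. This follows from standard arguments.

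\begin{proposition}\label{p.minimax}
If $\omega\le\Delta^2\le np$, then
$\Delta^2\lesssim\inf_{\tilde\Theta}\sup_{\Theta\in\cM_2(\Delta)}\E\|\tilde\Theta-\Theta\|^2\lp\Delta^2$.
\end{proposition}

The next theorem shows that the second term of $\psi$ is a computational cost.

\begin{theorem}[Low-Degree Lower Bound]\label{t.low}
Let $\omega\le\Delta^2\le np$, and let $D\ge\ell$ be an integer. Every estimator $\tilde\Theta$ of degree at most $D$ satisfies
\[
\sup_{\Theta\in\cM_2(\Delta)}\E\|\tilde\Theta-\Theta\|^2\ \ge\ c_0D^{-12}\big(\Delta^2+\sigma(np)^{3/8}\Delta^{3/4}\big),
\]
where $c_0\in(0,1)$ is an absolute constant. For $n=p$, the same holds over the tournament matrices within distance $\Delta$ of an SST matrix.
\end{theorem}

For polylogarithmic $D$, Theorems \ref{t.two} and \ref{t.low} match up to logarithms. The gap to the minimax risk is the factor $1+(r_*/\Delta^2)^{5/8}$. When it is polynomial in $np$, it persists for $D$ a small power of $np$.

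\begin{corollary}[Optimal Remainder]\label{c.rem}
Suppose an estimator of degree at most $D$, with $D\ge\ell$, has risk at most $B\operatorname{dist}^2(\Theta,\cM_2)+r$ for all $\Theta\in[0,1]^{n\times p}$, where $B\ge1$ and $r\ge\omega$. Then $r\gtrsim(BD^{12})^{-8/5}\,r_*$.
\end{corollary}

Thus the exponent in Corollary \ref{c.oracle} cannot be lowered by such estimators, even when both the degree and the leading factor are $(np)^{o(1)}$.

\section{DISCUSSION}

One permutation and two permutations behave differently under misspecification. In the first case, the statistically optimal remainder is attained in polynomial time. In the second, there is a polynomial low-degree gap whenever $r_*$ exceeds $\omega$ by a polynomial factor. Since $r_*/\omega=\{(n\wedge p)^3/(\sigma^2(n\vee p)^2)\}^{1/5}$, this happens for matrices that are neither too elongated nor too noisy.

Theorem \ref{t.low} does not cover $\Delta^2$ much smaller than $\omega$. In the exact square model with $\sigma=1$, Theorem \ref{t.two} gives $n^{9/8}$, but we do not claim that this is optimal there. A lower bound for all polynomial-time algorithms, by reduction from a standard problem, would also be valuable. Finally, we have not optimized the logarithmic factors or the running time, and the estimator has not been studied numerically.

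\section{PROOFS OF THE MAIN THEOREMS}

If $\sigma^2>(n\wedge p)/2$, the bounds in Theorems \ref{t.one} and \ref{t.two} are of order at least $np$, and there is nothing to prove. Otherwise the four submatrices satisfy our assumptions. Both classes are closed under taking submatrices, and Proposition \ref{p.sort} covers the last sorting step. It therefore suffices to take $n,p$ to be powers of two and to bound $\E\|M-\Theta^*\|^2$ after $\ell$ rounds.

Within a round we condition on $M$ and write
\[
X=\Theta^*-M,\qquad e=\|X\|^2,\qquad e'=\|M'-\Theta^*\|^2\le np .
\]

\begin{lemma}\label{l.noise}
Let $Z$ be the noise in one copy. Each instance of the following holds with probability at least $1-(2np)^{-10}$.
\begin{itemize}
\item[(i)] Let each entry of an $n_1\times n_2$ matrix $\tilde Z$, with $n_1,n_2\le n\vee p$, be either zero or $|S|^{-1/2}\sum_{s\in S}Z_s$, for fixed disjoint sets $S$ of positions. Then $\|\tilde Z\|_\op^2\le\bs^2(n_1+n_2+\sigma^2)$.
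\item[(ii)] Let $Z_0$ be a fixed $a\times q$ submatrix of $Z$ with $a\ge\sigma^2$, and let $H\in\R^{q\times a}$ be fixed. Then $\|Z_0H\|_\op^2\le\bs^2a\|H\|_\op^2$.
\end{itemize}
\end{lemma}

A round uses $O(\ell^2(n+p))$ instances of Lemma \ref{l.noise}. Their failure contributes $O(1)$ to $\E e'$, so we work on the event that all of them hold.

\begin{lemma}\label{l.round}
For any choice of $G_\cV\in\cV$,
\[
e'\lp1+\|\Theta-\Theta^*\|^2+\Big\|X-\sum_\cV G_\cV\Big\|^2+\sum_\cV\lambda_\cV\|G_\cV\|_* .
\]
\end{lemma}

\paragraph{Proof of Theorem \ref{t.one}.}
Let $r_1=\sigma^2p+\sigma^{4/3}np^{1/3}$. Then $nph^2=\sigma^2n/h\le r_1$. In each row and at each dyadic length, at most $1/h$ intervals have oscillation above $h$. So each row has at most $2/h$ leaves of each length, and at most $2\sigma^2/h$ entries outside its leaves. It follows that $\sum_Q\lambda_{\cV_Q}^2\lp\sigma^2(n/h+p)=r_1$.

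On $I_Q\times Q$, set $(G_Q)_{rc}=\Theta^*_{rc}-\max_{c'\in Q}M_{rc'}$. Then
\[
\Big\|X-\sum_QG_Q\Big\|^2\le nph^2+2\sigma^2n/h\le3r_1,\qquad \sum_Q\|G_Q\|^2\le2e+2r_1 .
\]
The columns of $G_Q$ in $Q$ form a chain. By Proposition \ref{p.chain} and Cauchy--Schwarz, the penalty is $\lp\sqrt{r_1(e+r_1)}$. Lemma \ref{l.round} gives $\E e'\le e/2+C\ell^C(\|\Theta-\Theta^*\|^2+r_1)$. Iterating $\ell$ times from $e\le np$ proves the theorem. \qed

\paragraph{Proof of Theorem \ref{t.two}.}
Until the last step, the constants in $\lp$ do not depend on $\epsilon$. Fix orders of the rows and columns that make $\Theta^*$ bi-isotonic. The symbol $\prec$ and the word ``top'' refer to these orders. Write $\psi=\psi(\Delta)$, and define
\[
\tau=\Delta^2/\psi\le1,\qquad h_0=\frac{\psi^2}{\Delta^3\sqrt{np}},\qquad \rho=\epsilon^4e+\psi/\epsilon .
\]
Since $\psi(\Delta)/\Delta^2$ is decreasing in $\Delta$, direct substitution gives
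\begin{equation}\label{ident}
h_0^2\tau^3np=\psi,\qquad \sigma^2\sqrt{np/h_0}\le\psi,\qquad \frac1{\Lambda\tau}\le\epsilon^4 .
\end{equation}

\emph{Step 1. Counting leaves.} Along each diagonal of level-$K$ blocks, the oscillations of $M$ sum to at most one. So at most $2K/(\epsilon h)$ of these blocks have oscillation above $\epsilon h$. The parent of a leaf has oscillation above $\epsilon h$, whence
\begin{equation}\label{count}
\sum_Rd_R=\sum_Qd_Q\le\frac{4K}{\epsilon h},\qquad\text{and moreover}\qquad \frac{\sigma^2K}h\le\frac{\sigma^2np}\omega\le\omega .
\end{equation}
The finest level exceeds $nph/(2\omega)$. Hence at most $4\omega/(\epsilon h^2)$ entries lie outside the leaves of $h$. This also holds when $h$ has no level, because then $np<\omega/h$.

\emph{Step 2. Guarantees for the partitions.} Fix $(h,K)$. On each level-$K$ leaf, let $\mu$ be the maximum of $M$ on that leaf, and put $\Psi=\Theta^*-\mu$. Thus $X-\epsilon h\le\Psi\le X$. By \eqref{count}, $\sum_R\|\Psi_{[R]}\|^2\le2e+8nph/K$.

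The rows of $\Psi_{[R]}$ form a chain, and the rows of $\mu_{[R]}$ are identical. Proposition \ref{p.chain} therefore gives a partition $P_0$, with at most $m$ cells per strip, such that
\[
\zeta_R:=1+\|(I-P_0)\Theta^*_{[R]}\|^2+\|(\Theta-\Theta^*)_{[R]}\|^2
\quad\text{satisfies}\quad \sum_R\zeta_R\lp e/\Lambda+\Delta^2 .
\]

Consider $P_1$. Let $Z',Z''$ be the noises in $Y'_{[R]},Y''_{[R]}$. Apply Lemma \ref{l.noise}(ii) with $H$ an orthonormal basis of the row space of $\Theta_{[R]}$, padded with zero columns. For all unit vectors $x$,
\[
|x^\top\Theta_{[R]}Z'^\top x|\le\|\Theta_{[R]}^\top x\|\,\bs\sqrt a\le\tfrac14\|\Theta_{[R]}^\top x\|^2+\bs^2a,
\]
and likewise for $Z''$. Conditioning on $Z''$ and using both parts of the lemma gives $\|Z'Z''^\top\|_\op\le\bs^2(2a+\sqrt{ab\,d_R})$. So the matrix $A$ that is clustered satisfies
\[
\tfrac12\Theta_{[R]}\Theta_{[R]}^\top\preceq A^2\preceq\tfrac32\Theta_{[R]}\Theta_{[R]}^\top+2\gamma_RI .
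\]
The upper bound gives $\|(I-P_0)A\|_\op^2\le3\zeta_R+2\gamma_R$. The lower bound shows that every $\Theta_{[R]}w$ equals $Aw'$ for some $w'$ with $\|w'\|^2\le2\|w\|^2$.

For $P_2$ and $P_3$, Lemma \ref{l.noise}(i) bounds the squared operator norm of the noise by $\bs^2(2a+d_R)$ and $\bs^2(2n+p)$, respectively. In all three cases, Proposition \ref{p.cluster} and the triangle inequality now apply. With expectations over the sampled partitions, they give
\begin{align}
\E\|(I-P_1)\Theta^*_{[R]}w\|^2&\le\theta_{1,R}^2\|w\|^2&&\text{for all }w\in\R^{W_R},\label{g1}\\
\E\|(I-P_2)\Theta^*_{[R]}w\|^2&\le\theta_{2,R}^2\|w\|^2&&\text{for }w\in\R^{W_R}\text{ constant on column strips},\label{g2}\\
\E\sum_R\|(I-P_3)\Theta^*_{[R]}w_{W_R}\|^2&\le\theta_3^2\|w\|^2&&\text{for all }w\in\R^p,\label{g3}
\end{align}
where $\theta_{1,R}^2=C(\zeta_R+\gamma_R)$, $\theta_{2,R}^2=C(\zeta_R+\bs^2(a+d_R))$ and $\theta_3^2=C(\sum_R\zeta_R+\bs^2(n+p))$.

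By \eqref{count} and Cauchy--Schwarz, $\sum_R\sqrt{ab\,d_R}\le2\sqrt{np/(\epsilon h)}$. Together with \eqref{ident} and \eqref{count}, this yields
\begin{equation}\label{theta}
\sum_R\theta_{1,R}^2\lp\rho\ \ \text{if }h>h_0,\qquad\qquad \sum_R\theta_{2,R}^2+\theta_3^2\lp\tau\rho\ \ \text{for all }h .
\end{equation}

\emph{Step 3. Bands of the residual.} Let $\phi_h(x)=\min\{h,(x-h)_+\}$. For $x\le1$ we have $0\le x_+-\sum_h\phi_h(x)\le2^{-\ell}$. Let $f^{h,K}$ equal $\phi_h(\Psi)$ on the level-$K$ leaves of $h$, and zero elsewhere. On these leaves,
\[
0\le\phi_h(X)-f^{h,K}\le\epsilon h\,\one\{X>h\},
\]
and the right side sums over $h$ to at most $2\epsilon X_+$. Outside the leaves of $h$, Step 1 bounds the squared norm of $\phi_h(X)$ by $4\omega/\epsilon$. Hence
\begin{equation}\label{bands}
\Big\|X_+-\sum_{h,K}f^{h,K}\Big\|^2\lp\epsilon^2e+\omega/\epsilon .
\end{equation}

Fix $(h,K)$ and write $f=f^{h,K}$. Let $\Omega_t$ be the set of positions in level-$K$ leaves where $\Psi>t$, and let $\Omega_t(r)$ be its section in row $r$. Then
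\[
f=\int_h^{2h}\one_{\Omega_t}\,dt,\qquad \|f\|^2\le h^2|\Omega_h|\le e .
\]
For $r'\prec r$ in a strip $R$, we have $\Omega_t(r')\subset\Omega_t(r)$. For any $T\subset W_R$,
\begin{equation}\label{mono}
\int_h^{2h}\big|T\cap\Omega_t(r)\setminus\Omega_t(r')\big|\,dt\le\langle\Theta^*_r-\Theta^*_{r'},\one_T\rangle .
\end{equation}

\emph{Step 4. From single directions to whole rows.} For a partition $P$, let $[r]$ be the cell of $r$. Every matrix $g$ satisfies
\begin{equation}\label{pairs}
\|(I-P)g\|^2=\sum_r\frac1{|[r]|}\sum_{r'\in[r],\,r'\prec r}\|g_r-g_{r'}\|^2 .
\end{equation}
Let $g$ have entries in $[0,h]$. Suppose a set of rows $S$ and a vector $u$ satisfy $\|g_r-g_{r'}\|_1\le3|u_r-u_{r'}|$ whenever $r\in S$, $r'\in[r]$ and $r'\prec r$. By Cauchy--Schwarz and \eqref{pairs} applied to $u$, the rows $r\in S$ contribute to \eqref{pairs} at most
\begin{equation}\label{contrib}
3h\sqrt{|S|}\,\|(I-P)u\| .
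\end{equation}

Now let $g$ be supported on the level-$K$ leaves. Suppose there are sets $T(r)\subset W_R$, increasing in $r$ within each strip, such that
\begin{equation}\label{lip}
\|g_r-g_{r'}\|_1\le3\langle\Theta^*_r-\Theta^*_{r'},\one_{T(r)}\rangle\qquad\text{for }r'\prec r\text{ in the same strip}.
\end{equation}
In a strip $R$, let $S_k$ be the rows whose rank from the top lies in $[2^k,2^{k+1})$. Let $T_k=T(r)$ for the row $r$ of rank $2^k$. Then $T(r)\subset T_k$ on $S_k$, and $\sum_k2^k|T_k|\le2\sum_{r\in R}|T(r)|$.

Apply \eqref{contrib} with $S=S_k$ and $u=\Theta^*_{[R]}\one_{T_k}$, and use \eqref{g1} or \eqref{g2}. Summing over $k$ and $R$ by Cauchy--Schwarz gives
\begin{equation}\label{resolve}
\E\|(I-P_i)g\|^2\lp\Big(h^2\sum_r|T(r)|\Big)^{1/2}\Big(\sum_R\theta_{i,R}^2\Big)^{1/2}.
\end{equation}
This holds for $i=1$. It holds for $i=2$ if every $T(r)$ is a union of column strips.

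\emph{Step 5. Bands with $h>h_0$.} By \eqref{mono}, condition \eqref{lip} holds for $g=f$ and $T(r)=\Omega_h(r)$. So \eqref{resolve} and \eqref{theta} give
\begin{equation}\label{large}
\E\|f-P_1f\|^2\lp\sqrt{e\rho}.
\end{equation}

\emph{Step 6. Bands with $h\le h_0$.} Let $\chi(x)=\min\{1,(2x/\tau-1)_+\}$. This function vanishes for $x\le\tau/2$ and equals one for $x\ge\tau$. For $(r,c)$ in a leaf $R\times Q$, let $\alpha_t(r,c)$ be $\chi$ of the fraction of $\{r\}\times Q$ that lies in $\Omega_t$. Let $\beta_t(r,c)$ be $\chi$ of the fraction of $R\times\{c\}$ that lies in $\Omega_t$. With integrals over $[h,2h]$, write $f=g^{\rm row}+g^{\rm col}+g^{\rm cor}$, where
\[
g^{\rm row}=\int\one_{\Omega_t}\alpha_t\,dt,\quad
g^{\rm col}=\int\one_{\Omega_t}(1-\alpha_t)\beta_t\,dt,\quad
g^{\rm cor}=\int\one_{\Omega_t}(1-\alpha_t)(1-\beta_t)\,dt .
\]

Fix $t$, a leaf, and rows $r'\prec r$ in it. Their sections of $\Omega_t$ are the top $l'$ and the top $l\ge l'$ columns of the leaf. Put $\alpha=\chi(l/b)$, $\alpha'=\chi(l'/b)$ and $k=\lceil\tau b\rceil$. The quantity $l'(\alpha-\alpha')$ vanishes unless $l'<\tau b$, so it is at most $2(l\wedge k-l'\wedge k)$. The $\ell_1$ distances between the two rows of $\one_{\Omega_t}\alpha_t$, and of $\one_{\Omega_t}(1-\alpha_t)$, are therefore
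\begin{align}
(l-l')\alpha+l'(\alpha-\alpha')&\le3(l-l')\,\one\{l>\tau b/2\},\label{d1}\\
(l-l')(1-\alpha)+l'(\alpha-\alpha')&\le3(l\wedge k-l'\wedge k).\label{d2}
\end{align}
Multiplying by a function of the column with values in $[0,1]$ preserves both bounds.

\emph{Long rows.} Let $T(r)$ be the union of the column strips $Q$ with $|\Omega_h(r)\cap Q|>\tau b/2$. By \eqref{d1} and \eqref{mono}, condition \eqref{lip} holds for $g^{\rm row}$. Also $h^2\sum_r|T(r)|\le2h^2|\Omega_h|/\tau\le2e/\tau$. So \eqref{resolve} and \eqref{theta} give $\E\|(I-P_2)g^{\rm row}\|^2\lp\sqrt{e\rho}$.

\emph{Long columns.} Within a leaf, $1-\alpha_t$ depends only on the row. The transposed argument therefore gives $\E\|g^{\rm col}(I-P_4)\|^2\lp\sqrt{e\rho}$.

\emph{Corners.} If $\tau b<1$, then $\alpha_t=1$ on $\Omega_t$ and $g^{\rm cor}=0$. Otherwise, let $T$ consist of the top $k$ columns of every column strip, so that $|T|\le2\tau p$. Let $S$ consist of the top $\lfloor\tau a\rfloor$ rows of every row strip. Outside $S$ we have $\beta_t=1$ on $\Omega_t$, so $g^{\rm cor}$ vanishes there. Thus only rows in $S$ contribute to \eqref{pairs}.

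By \eqref{d2} and \eqref{mono}, the bound \eqref{contrib} applies with $u_r=\langle\Theta^*_r,\one_{T\cap W_R}\rangle$ for $r\in R$. Using \eqref{g3}, \eqref{theta} and \eqref{ident},
\[
\E\|(I-P_3)g^{\rm cor}\|^2\le3h\sqrt{\tau n}\,\theta_3\sqrt{2\tau p}\lp\sqrt{h_0^2\tau^3np\,\rho}=\sqrt{\psi\rho}.
\]
Altogether,
\begin{equation}\label{small}
\E\|f-P_2g^{\rm row}-g^{\rm col}P_4-P_3g^{\rm cor}\|^2\lp\sqrt{(e+\psi)\rho}.
\end{equation}

\emph{Step 7. The penalty.} The restrictions of $P_1f$, $P_2g^{\rm row}$ and $P_3g^{\rm cor}$ to a column strip belong to the corresponding pieces. So do the restrictions of $g^{\rm col}P_4$ to a row strip. We take these as the matrices $G_\cV$.

Each of $f,g^{\rm row},g^{\rm col},g^{\rm cor}$ is a signed sum of some of the four matrices $\int\one_{\Omega_t}\alpha_t^i\beta_t^j\,dt$, with $i,j\in\{0,1\}$. These lie between $0$ and $f$. They are nondecreasing in both true orders within each leaf. Hence their columns form a chain in each column strip, and their rows form a chain in each row strip. Projections do not increase the nuclear norm. So Proposition \ref{p.chain} gives $\sum_\cV\|G_\cV\|_*^2\lp e$.

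For each partition, \eqref{count} shows that the squared weights of its pieces sum to
\[
\lp\sigma^2\Big(n+p+\frac{mK}{\epsilon h}\Big)\lesssim\omega+\frac{\Lambda\omega}\epsilon\lesssim\frac\psi{\epsilon^5}.
\]
There are $O(\ell^2)$ pairs $(h,K)$. By Cauchy--Schwarz, the total penalty is $\lp\sqrt{e\psi/\epsilon^5}\le\epsilon^2e+\psi/\epsilon^7$.

\emph{Step 8. Contraction.} The negative part of $X$ is treated in the same way, with $1-\Theta^*$ and $1-M$ in place of $\Theta^*$ and $M$. This changes neither the leaves nor \eqref{g1}--\eqref{g3}. Note that
\[
\sqrt{(e+\psi)\rho}\le\epsilon^2(e+\psi)+\rho/\epsilon^2\lesssim\epsilon^2e+\psi/\epsilon^3 .
\]
Inserting \eqref{bands}, \eqref{large}, \eqref{small} and Step 7 into Lemma \ref{l.round} gives
\[
\E e'\le C\ell^C\big(\epsilon^2e+\psi/\epsilon^7\big),
\]
with $C$ independent of $\epsilon$. Choose $C_0$ so that $C\ell^C\epsilon^2\le1/2$. After $\ell$ rounds, the expected error is at most $2^{-\ell}np+2C\ell^C\psi/\epsilon^7\lp\psi$. \qed

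\paragraph{Proof of Theorem \ref{t.low}.}
We use the cumulant bounds of Schramm and Wein (2022, Theorems 2.2 and 2.7).

\begin{lemma}[Schramm and Wein]\label{l.sw}
Let $V\in\R^N$ be a bounded random vector and $x$ a bounded function of $V$. For a multi-index $\alpha$, let $\kappa_\alpha$ be the joint cumulant of $x$ and $\alpha_i$ copies of each $V_i$. Let $F$ be a polynomial of degree at most $D$.
\begin{itemize}
\item[(i)] If $Y=V+N(0,I)$, then $\E(F(Y)-x)^2\ge\E x^2-\sum_{|\alpha|\le D}\kappa_\alpha^2/\alpha!$.
\item[(ii)] If $V\in[t_0,t_1]^N\subset(0,1)^N$ and the $Y_i$ are conditionally independent Bernoulli$(V_i)$, then
$\E(F(Y)-x)^2\ge\E x^2-\sum_{\alpha\in\{0,1\}^N,\,|\alpha|\le D}\kappa_\alpha^2\,\{t_0(1-t_1)\}^{-|\alpha|}$.
\end{itemize}
\end{lemma}

Put $\psi_1=\sigma(np)^{3/8}\Delta^{3/4}$ and $\Gamma=C_1D^6$, with $C_1$ a large absolute constant. If $\psi_1\le\Gamma^2\Delta^2$, Proposition \ref{p.minimax} proves the bound. Assume otherwise, and set
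\[
\tau=\Gamma\Delta^2/\psi_1\le1/\Gamma,\qquad K_0=\tau^2\sqrt{np}/\Delta,\qquad K=\lceil K_0\rceil,\qquad h=1/(32K).
\]
Since $\Delta^2\ge\omega$, we have $\tau^2K_0=\Gamma^4\Delta^4/(\sigma^4np)\ge1$. Thus $K\le2K_0$, and
\begin{equation}\label{param}
\tau^2K\ge1,\qquad \frac{2\tau^2(n\wedge p)}K\ge\frac{(n\wedge p)\Delta}{\sqrt{np}}\ge1,\qquad
\frac{\tau^3\sqrt{np}}{\sigma^2K^{5/2}}\le\frac{\tau^3\sqrt{np}}{\sigma^2K_0^{5/2}}=\Gamma^{-2}.
\end{equation}

\emph{The prior.} By \eqref{param}, $K\le n\wedge p$. Cut the rows into $K$ strips with sizes between $n/(2K)$ and $2n/K$, and cut the columns likewise. Let $u_r$, $v_c$ and $z_{ij}$ be independent Bernoulli$(\tau)$ variables, attached to the rows, the columns and the blocks. For $(r,c)$ in block $(i,j)$, set
\[
\Theta^*_{rc}=\tfrac12+h(i+j)+h\,z_{ij}u_rv_c,\qquad
\Theta_{rc}=\tfrac12+h(i+j)+\xi_{rc},
\]
where $\xi_{rc}=h(z_{ij}-\tau)(u_r-\tau)(v_c-\tau)$. Both matrices have entries in $[1/2,3/4]$. Order the rows by $(i,u_r)$ and the columns by $(j,v_c)$, lexicographically. This shows that $\Theta^*\in\cM_2$.

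Let $\mathcal G$ be the event that at most a fraction $2\tau$ of the $z_{ij}$ equal one, and that the same holds for the $u_r$ and the $v_c$ within every strip. Entrywise,
\[
\Theta^*-\Theta=h\big\{\tau(zu+zv+uv)-\tau^2(z+u+v)+\tau^3\big\}.
\]
On $\mathcal G$, each product of two variables is nonzero on at most $16\tau^2np$ positions. Each single variable is nonzero on at most $8\tau np$ positions. Hence $\|\Theta^*-\Theta\|\le22h\tau^2\sqrt{np}\le\Delta$ on $\mathcal G$. By \eqref{param}, each of the $2K+1$ binomial counts has mean at least $1/(4\tau)$. Chernoff's inequality gives
\begin{equation}\label{chern}
\mathbb P(\mathcal G^c)\le(2K+1)\exp\{-1/(12\tau)\}\le2^D\exp\{-1/(12\tau)\}.
\end{equation}

\emph{The Bayes risk.} Fix a position $s_0$, and apply Lemma \ref{l.sw} with $x=\xi_{s_0}$, which is centered. Under (A1), use part (i) with $V=\Theta/\sigma$. Under (A2), use part (ii) conditionally on the counts $N_s$, and then average using $\E\binom{N_s}j=\sigma^{-2j}/j!$. Cumulants of order at least two are invariant under shifts. In both cases,
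\begin{equation}\label{cum}
\E(\tilde\Theta_{s_0}-\Theta_{s_0})^2\ge h^2\tau^3(1-\tau)^3-\sum_{k=1}^D\Big(\frac{16}{\sigma^2}\Big)^k\sum_{s_1,\dots,s_k}\kappa(\xi_{s_0},\dots,\xi_{s_k})^2 ,
\end{equation}
where the inner sum runs over sequences of positions. The constant $16$ is large enough for \eqref{cum} to hold even when two independent data sets are observed.

Suppose that $s_0,\dots,s_k$ meet $\nu_1$ rows, $\nu_2$ columns and $\nu_3$ blocks. Expand the cumulant in products of moments over set partitions. The absolute values of the coefficients sum to at most $(k+1)^{k+1}$. Every moment of positive order of a centered Bernoulli$(\tau)$ variable has modulus at most $\tau$. Hence
\[
|\kappa(\xi_{s_0},\dots,\xi_{s_k})|\le(k+1)^{k+1}h^{k+1}\tau^{\nu_1+\nu_2+\nu_3}.
\]

A nonzero cumulant must meet two conditions. First, every row, column and block that occurs must occur at least twice, since otherwise every product of moments vanishes. So $\nu_i-1\le k/2$ for $i=1,2,3$. Second, regard the strips met as vertices and the blocks met as edges. This graph must be connected, since otherwise the variables split into two independent families. So at most $\nu_3+1$ strips are met, and two of them are fixed by $s_0$.

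Classify the sequences by which of their positions share a row, a column, a row strip or a column strip. There are at most $(k+1)^{4(k+1)}$ classes. A class that meets the two conditions contains at most $K^{\nu_3-1}(2n/K)^{\nu_1-1}(2p/K)^{\nu_2-1}$ sequences. Its contribution to the inner sum is at most
\[
(k+1)^{2(k+1)}h^{2k+2}\tau^6\Big(\frac{2\tau^2n}K\Big)^{\nu_1-1}\Big(\frac{2\tau^2p}K\Big)^{\nu_2-1}(\tau^2K)^{\nu_3-1}.
\]
By \eqref{param}, the three bases are at least one, so their exponents may be raised to $k/2$. Also $(k+1)^{6(k+1)}\le(2D)^{12k}$. The subtracted term in \eqref{cum} is therefore at most
\[
h^2\tau^6\sum_{k\ge1}\Big(32(2D)^{12}\,\frac{h^2\tau^3\sqrt{np/K}}{\sigma^2}\Big)^k
\le h^2\tau^6\sum_{k\ge1}\big(32(2D)^{12}\Gamma^{-2}\big)^k\le h^2\tau^6 .
\]
Summing over $s_0$ and using $K\le2K_0$,
\begin{equation}\label{bayes}
\E\|\tilde\Theta-\Theta\|^2\ge\tfrac12np\,h^2\tau^3\gtrsim\Delta^2/\tau=\psi_1/\Gamma .
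\end{equation}

\emph{Restriction to $\mathcal G$.} Let $\mathcal E$ be the risk conditionally on $(u,v,z)$. Under (A2), also fix the counts throughout this paragraph. Then $\mathcal E$ is a nonnegative polynomial of degree at most $6D$ in independent Bernoulli$(\tau)$ variables. Hypercontractivity (O'Donnell, 2014, Theorem 10.21) gives $\E\mathcal E^4\le(9/\tau)^{6D}(\E\mathcal E^2)^2$. H\"older's inequality gives $\E\mathcal E^2\le(\E\mathcal E)^{2/3}(\E\mathcal E^4)^{1/3}$. Together they yield $(\E\mathcal E^2)^{1/2}\le(9/\tau)^{3D}\E\mathcal E$. By \eqref{chern} and $1/\tau\ge C_1D^6$,
\[
\E[\mathcal E\one_{\mathcal G^c}]\le(9/\tau)^{3D}\,\mathbb P(\mathcal G^c)^{1/2}\,\E\mathcal E\le\tfrac12\E\mathcal E .
\]

So at least half of the Bayes risk in \eqref{bayes} comes from $\mathcal G$, where $\Theta\in\cM_2(\Delta)$. Since $\psi(\Delta)\le2\psi_1$, this proves the first statement.

\emph{Tournaments.} Split the players into two teams of size $\lfloor n/2\rfloor$. If $n$ is odd, let the remaining player beat everyone. Set the winning probabilities within teams to $1/2$. For the first team against the second, use the construction above in dimension $\lfloor n/2\rfloor$, with $\Delta/\sqrt2$ in place of $\Delta$. Because $\Theta^*\in\cM_2$ has entries at least $1/2$, it extends to an SST matrix. On $\mathcal G$, the extension of $\Theta$ is within distance $\Delta$ of that matrix. The two off-diagonal blocks supply two independent data sets, which \eqref{cum} allows. When the construction is not needed, the bound $c\Delta^2$ follows from the proof of Proposition \ref{p.minimax} with antisymmetric signs. \qed

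\paragraph{Proof of Corollary \ref{c.rem}.}
Put $\delta=(c_0D^{-12}/2B)^{8/5}$ and $\Delta^2=\delta r_*\le np$. If $\Delta^2<\omega$, then $r\ge\delta r_*$ by assumption. Otherwise Theorem \ref{t.low} gives $B\delta r_*+r\ge c_0D^{-12}\delta^{3/8}r_*=2B\delta r_*$, and again $r\ge\delta r_*$. \qed

\section*{SUPPLEMENT: PROOFS OF THE PROPOSITIONS AND TECHNICAL LEMMAS}

\paragraph{Proof of Proposition \ref{p.sort}.}
Label the rows of $\Theta^*\in\cM_2$ as $x_1\le\dots\le x_n$. Put $\delta_r=\|A_r-x_r\|$ and $\delta^2=\sum_r\delta_r^2$. Call a pair $r<r'$ an \emph{upset} if $r$ beats $r'$. For an upset,
\[
\|x_{r'}-x_r\|-\delta_r-\delta_{r'}\le\|(A_{r'}-A_r)_+\|\le\|(A_r-A_{r'})_+\|\le\delta_r+\delta_{r'},
\]
so $\|x_{r'}-x_r\|\le4(\delta_r\vee\delta_{r'})$.

Fix $t>0$. Walk along the polygonal curve through $x_1,\dots,x_n$. Mark its start, and mark a new point whenever the distance from the last mark reaches $t$. The marks divide the indices into consecutive, possibly empty, classes $I_j$. Increments along the curve have nonnegative inner products. So for $r\in I_i$ and $r'\in I_j$,
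\begin{equation}\label{cells}
(|i-j|-1)t^2\le\|x_r-x_{r'}\|^2\le(|i-j|+1)^2t^2 .
\end{equation}
From each upset between $I_{<j}$ and $I_{>j}$, put the member with the larger error in a set $F_j$. If $r\in F_j\cap I_i$, then \eqref{cells} gives $1\le|i-j|\le16\delta_r^2/t^2$. Hence $\sum_j|F_j|\le32\delta^2/t^2$.

Fix $j$, and put $q=|F_{j-1}|+|F_j|$ and $N=|I_{<j}|$. A row in $I_{>j}\setminus F_j$ has at least $N-|F_j|$ wins. A row in $I_{<j-1}\setminus F_{j-1}$ has at most $|F_{j-1}|$ wins outside $I_{<j}$. If such a row has $N-|F_j|$ wins or more, it loses fewer than $q$ games within $I_{<j}$. Counting the games among these rows shows that there are at most $2q$ of them.

Thus, apart from $3q$ rows, all of $I_{<j-1}$ is placed before all of $I_{>j}$. It follows that at most $12q$ rows of one of these two sets receive a position in the other. Summing over $j$ and using \eqref{cells},
\[
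\#\{r:\|x_r-x_{\hat\pi(r)}\|>3t\}\lesssim\delta^2/t^2 .
\]
Integrating this tail over distances between $n^{-1/2}$ and $p^{1/2}$ gives $\sum_r\|x_r-x_{\hat\pi(r)}\|^2\lesssim\ell\delta^2+1$.

The same argument applies to the columns, and it is the only one needed for $\cM_1$. The triangle inequality then bounds $L(\Theta^*)$. The matrix $(\Theta^\uparrow_{\hat\pi(r),\hat\eta(c)})$ is feasible for the projection. Hence $\|\mathfrak s(A)-\Theta^*\|\le\sqrt{L(\Theta^*)}+2\delta$. \qed

\paragraph{Proof of Proposition \ref{p.chain}.}
First consider vectors $x_1\ge x_2\ge\dots\ge0$, padded with zeros, and an integer $k\ge1$. Make the indices below $2k$ singletons. For $i\ge1$, cut $[2^ik,2^{i+1}k)$ into $k$ intervals of length $2^i$. An interval with endpoints $r\le r'$ has sum of squares about its mean at most
\[
2^i\|x_r-x_{r'}\|^2\le2^i(\|x_r\|^2-\|x_{r'}\|^2).
\]
For fixed $i$, these bounds telescope to at most $2^i\|x_{2^ik}\|^2\le(2/k)\sum_{2^{i-1}k<r\le2^ik}\|x_r\|^2$. The total is at most $(2/k)\sum_r\|x_r\|^2$.

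Apply this to $\Psi_+$, and to $\Psi_-$ in the reverse order. The common refinement has at most $4k\ell$ intervals and error at most $4\|\Psi\|^2/k$. This proves the first claim for $m\ge4\ell$; for smaller $m$ it is trivial. Since $P\Psi$ has rank at most $m$, the singular values $s_1\ge s_2\ge\cdots$ of $\Psi$ satisfy $ms_{2m}^2\lesssim\ell\|\Psi\|^2/m$. Summing $s_j\lesssim\sqrt\ell\,\|\Psi\|/j$ proves the second claim. \qed

\paragraph{Proof of Proposition \ref{p.cluster}.}
Let $A$ have $q$ columns, let $\theta^2$ be the minimum in the statement, and put $\varrho=1+\|A\|_\op^2$. For $t=1,\dots,N=\lceil\varrho\log(2q)\rceil$, define recursively
\[
H_t=\exp\Big(\varrho^{-1}\sum_{s<t}B_s\Big),\qquad \Sigma_t=H_t/\tr H_t,\qquad B_t=A^\top(I-P^{(t)})A .
\]
Here $P^{(t)}\in\mathcal P$ is obtained by running, within each group, a polynomial-time constant-factor approximation for $m$-means (Jain and Vazirani, 2001) on the rows of $A\Sigma_t^{1/2}$. Since $\tr\Sigma_t=1$,
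\[
\langle\Sigma_t,B_t\rangle=\|(I-P^{(t)})A\Sigma_t^{1/2}\|^2\le C\theta^2 .
\]
Use the Golden--Thompson inequality and $\exp(x)\le1+2x$ on $[0,1]$. They give $\tr H_{t+1}\le(1+2C\theta^2/\varrho)\tr H_t$. Therefore $\|\sum_tB_t\|_\op\le\varrho\log q+2CN\theta^2$. Return $P^{(t)}$ for a uniformly random $t$. \qed

\paragraph{Proof of Lemma \ref{l.noise}.}
Put $v=4J\sigma^2$. Every noise entry satisfies
\begin{equation}\label{mom}
\E|Z_s|^j\le\tfrac12\,j!\,v^{j-1},\qquad j\ge2 .
\end{equation}
This is clear under (A1), as $\sigma\ge1$. Under (A2), $Z_s=J\sigma^2(N-\mu)$ with $N$ Poisson of mean $\mu\le1/(J\sigma^2)$, and $\E|N-\mu|^j\le\E N^j+\mu^j\le2\mu\,j!$.

For fixed matrices $A_s$, apply the subexponential matrix Bernstein inequality (Tropp, 2012, Theorem 6.2) to the Hermitian dilations of $Z_sA_s$. With the stated probability,
\[
\Big\|\sum_sZ_sA_s\Big\|_\op^2\lesssim\ell^2v\Big(\Big\|\sum_sA_sA_s^\top\Big\|_\op+\Big\|\sum_sA_s^\top A_s\Big\|_\op+v\max_s\|A_s\|_\op^2\Big).
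\]
In (i), each $A_s$ has at most one nonzero entry, equal to $|S|^{-1/2}$. The three terms are at most $n_2$, $n_1$ and $v$. In (ii), $A_{(r,c)}$ has $H_c$ as its row $r$ and is zero elsewhere. The three terms are at most $a\|H\|_\op^2$, $a\|H\|_\op^2$ and $v\|H\|_\op^2$. Since $v=12\ell\sigma^2$, both claims follow. \qed

\paragraph{Proof of Lemma \ref{l.round}.}
The pieces are independent of the third copy. Express $G\in\cV$ and the noise in the normalized indicators of the cells. This preserves the singular values of $G$. So Lemma \ref{l.noise}(i) gives $|\langle Z,G\rangle|\le\lambda_\cV\|G\|_*$ for all $G\in\cV$. Comparing the objective in \eqref{fit} at $(\hat G_\cV)$ and at $(G_\cV)$ gives the usual bound (Koltchinskii et al., 2011)
\[
\Big\|M+\sum_\cV\hat G_\cV-\Theta\Big\|^2\le\Big\|M+\sum_\cV G_\cV-\Theta\Big\|^2+4\sum_\cV\lambda_\cV\|G_\cV\|_* .
\]
The triangle inequality and Proposition \ref{p.sort} complete the proof. \qed

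\paragraph{Proof of Proposition \ref{p.minimax}.}
For the lower bound, let the entries of $\Theta$ be $1/2\pm\Delta/(4\sqrt{np})$ with independent uniform signs. Then $\Theta\in\cM_2(\Delta)$. As $\sigma\ge1$, the two possible laws of the data at a position have total variation distance bounded away from one. So each entry has Bayes risk $\gtrsim\Delta^2/(np)$.

For the upper bound, the coordinatewise monotone functions from $[0,1]^2$ to $[0,1]$ have $L_2$ entropy $O(t^{-2}\log^2(2/t))$ at radius $t$ (Gao and Wellner, 2007). Take $t^2=1/(n\wedge p)$ and enumerate the permutations. This gives a net $\mathcal N\subset[0,1]^{n\times p}$ of $\cM_2$ with squared radius $\lesssim n\vee p$ and $\log|\mathcal N|\lp n\vee p$.

Use a single copy, so that \eqref{mom} holds with $J=1$. For $F,F'\in\mathcal N$, Bernstein's inequality gives $\langle Z,F-F'\rangle\lesssim\sigma\|F-F'\|\sqrt y+\sigma^2y$ with probability at least $1-\exp(-y)$. By a union bound, least squares over $\mathcal N$ has risk $\lesssim\min_{F\in\mathcal N}\|F-\Theta\|^2+\sigma^2\log(2|\mathcal N|)\lp\Delta^2$. \qed

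\section*{REFERENCES}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Arora, S. and Kale, S. (2016). A combinatorial, primal-dual approach to semidefinite programs. \emph{Journal of the ACM} 63.

Carpentier, A. and Verzelen, N. (2025). Statistical and computational challenges in ranking. arXiv:2512.21111.

Chatterjee, S. (2015). Matrix estimation by universal singular value thresholding. \emph{Annals of Statistics} 43.

Chatterjee, S. and Mukherjee, S. (2019). Estimation in tournaments and graphs under monotonicity constraints. \emph{IEEE Transactions on Information Theory} 65.

Coppersmith, D., Fleischer, L. and Rudra, A. (2010). Ordering by weighted number of wins gives a good ranking for weighted tournaments. \emph{ACM Transactions on Algorithms} 6.

Flammarion, N., Mao, C. and Rigollet, P. (2019). Optimal rates of statistical seriation. \emph{Bernoulli} 25.

Gao, F. and Wellner, J. A. (2007). Entropy estimate for high-dimensional monotonic functions. \emph{Journal of Multivariate Analysis} 98.

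Graf, M., Carpentier, A. and Verzelen, N. (2024). Optimal level set estimation for non-parametric tournament and crowdsourcing problems. arXiv:2408.15356.

Jain, K. and Vazirani, V. V. (2001). Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation. \emph{Journal of the ACM} 48.

Koltchinskii, V., Lounici, K. and Tsybakov, A. B. (2011). Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion. \emph{Annals of Statistics} 39.

Kumar, A. and Kannan, R. (2010). Clustering with spectral norm and the $k$-means algorithm. \emph{Proceedings of FOCS}.

Liu, A. and Moitra, A. (2020). Better algorithms for estimating non-parametric models in crowd-sourcing and rank aggregation. \emph{Proceedings of COLT}.

Luo, Y. and Gao, C. (2024). Computational lower bounds for graphon estimation via low-degree polynomials. \emph{Annals of Statistics} 52.

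Ma, R., Cai, T. T. and Li, H. (2021). Optimal permutation recovery in permuted monotone matrix model. \emph{Journal of the American Statistical Association} 116. arXiv:1911.10604.

Mao, C., Pananjady, A. and Wainwright, M. J. (2020). Towards optimal estimation of bivariate isotonic matrices with unknown permutations. \emph{Annals of Statistics} 48.

O'Donnell, R. (2014). \emph{Analysis of Boolean Functions}. Cambridge University Press.

Pilliat, E., Carpentier, A. and Verzelen, N. (2024). Optimal rates for ranking a permuted isotonic matrix in polynomial time. \emph{Proceedings of SODA}. arXiv:2310.01133.

Schramm, T. and Wein, A. S. (2022). Computational barriers to estimation from low-degree polynomials. \emph{Annals of Statistics} 50.

Shah, N. B., Balakrishnan, S., Guntuboyina, A. and Wainwright, M. J. (2017). Stochastically transitive models for pairwise comparisons: statistical and computational issues. \emph{IEEE Transactions on Information Theory} 63.

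Shah, N. B., Balakrishnan, S. and Wainwright, M. J. (2019). Feeling the Bern: adaptive estimators for Bernoulli probabilities of pairwise comparisons. \emph{IEEE Transactions on Information Theory} 65.

Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. \emph{Foundations of Computational Mathematics} 12.

\endgroup
\end{document}
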